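\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage[pdfborder={0 0 0}]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\len}[1]{\lVert #1\rVert}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\capa}{cap}

\title{Euclidean Vehicle Routing with Pickups and Deliveries:\\ Approximation Schemes}
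\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study routing problems in the Euclidean plane in which a vehicle of capacity $k$ collects items at some terminals and delivers them to others.

For $k=1$, we compute a $(1+\eps)$-approximation in time $n^{1+o(1)}$ for the stacker crane problem and for the bipartite traveling salesman problem. The classical ratios for these problems are $9/5$, due to Frederickson, Hecht, and Kim [SICOMP 1978], and $2$, due to Chalasani and Motwani [SICOMP 1999]. For every fixed $k$, we give a polynomial-time approximation scheme when there is a fixed number of commodities, and a quasi-polynomial-time approximation scheme for the dial-a-ride problem, where each item has its own destination. To our knowledge, these are the first approximation schemes for any of these problems in the plane. They all follow from one theorem about tours of a vehicle with finitely many states.
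\end{abstract}

\section{Introduction}

In the \emph{capacitated vehicle routing problem (CVRP)}, a vehicle of capacity $k$ distributes identical items from a depot to $n$ terminals. Whether the Euclidean CVRP has a \emph{polynomial-time approximation scheme (PTAS)} was open for decades. The question motivated a line of work on random instances, from Haimovich and Rinnooy Kan~\cite{HR85} to Nie and Zhou~\cite{NZ24}, and a line of quasi-polynomial schemes, from Das and Mathieu~\cite{DM15} to Sitters~\cite{Sit25}. A PTAS was recently announced by Friggstad, Grandoni, Mousavi, Ren, and Salavatipour~\cite{FGMRS26}.

In the CVRP, all items leave from the same point. We remove this assumption. The vehicle starts and ends empty at a depot, carries at most $k$ items at a time, and never sets an item down before its destination. The objective is a tour of minimum length. There are two classical models.
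\begin{itemize}
\item In the \emph{$k$-delivery problem} with $g$ commodities, each terminal supplies or requests one item of one commodity. Items of the same commodity are interchangeable. The CVRP is the case where $g=1$ and all supplies are at the depot. The case $g=k=1$ is the \emph{bipartite traveling salesman problem (bipartite TSP)}.
\item In the \emph{dial-a-ride problem}, each of $n$ items has its own origin and destination. The case $k=1$ is the \emph{stacker crane problem}.
\end{itemize}

Each of these problems contains the TSP. In general metrics, the stacker crane problem has a $9/5$-approximation~\cite{FHK78}, the bipartite TSP has a $2$-approximation~\cite{CM99}, and the $k$-delivery problem with one commodity has a $5$-approximation~\cite{CKR01}. In the plane, we know of near-optimal algorithms only for random instances~\cite{Ste78,TPF13}.

\paragraph{The Obstacle.}
The schemes of Arora~\cite{Aro98} and Mitchell~\cite{Mit99} for the Euclidean TSP patch a tour so that it crosses each cut only a few times. This is impossible here. If a region has a large surplus of items, then every solution leaves it many times with a load. A dynamic program must therefore describe a large flow on the boundary of every cell.

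\subsection{Our Results}

Our algorithms are randomized. A \emph{$(1+\eps)$-approximation} always returns a feasible solution, and its expected cost is at most $1+\eps$ times the optimum. We assume $0<\eps\le 1/2$ and $n\ge 4$, and we count operations on a real RAM.

\begin{theorem}\label{thm:unit}
The stacker crane problem and the bipartite TSP in $\mathbb{R}^2$ have $(1+\eps)$-approximations with running time $n\cdot\exp\big(\eps^{-O(1)}\sqrt{\log n}\,(\log\log n)^2\big)$.
\end{theorem}

\begin{theorem}\label{thm:delivery}
For every fixed $k$ and $g$, the $k$-delivery problem with $g$ commodities in $\mathbb{R}^2$ has a PTAS.
\end{theorem}

\begin{theorem}\label{thm:darp}
The dial-a-ride problem in $\mathbb{R}^2$ has a $(1+\eps)$-approximation with running time $\exp\big((k\log n/\eps)^{O(k)}\big)$. For fixed $k$, it has a PTAS when the largest and smallest origin--destination distances have a bounded ratio.
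\end{theorem}

We derive all three results from the following problem.

\begin{definition}[routing with states]\label{def:problem}
We are given a set $\Sigma$ of $q$ \emph{states} and $n$ \emph{jobs}. Job $j$ has a start point $s_j$, an end point $t_j$, and a nonempty set $T_j\subseteq\Sigma\times\Sigma$ of \emph{transitions}. If $s_j\ne t_j$, then $T_j$ has a single element. A \emph{solution} is a cyclic order of the jobs and a transition $(\sigma_j,\sigma'_j)\in T_j$ for each job, such that $\sigma'_j=\sigma_{j^+}$, where $j^+$ is the successor of $j$. Its cost is $\sum_j \big(d(s_j,t_j)+d(t_j,s_{j^+})\big)$. The instance is \emph{forced} if every $T_j$ has a single element.
\end{definition}

\begin{theorem}\label{thm:main}
On feasible instances of routing with states in $\mathbb{R}^2$, Algorithm~\ref{alg:main} is a $(1+\eps)$-approximation with running time $n^{(q/\eps)^{O(1)}}$. On forced instances, its running time is
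\[n\cdot\exp\big((q/\eps)^{O(1)}\sqrt{\log n}\,(\log\log n)^2\big).\]
\end{theorem}

\begin{algorithm}[h]
\caption{Algorithm for routing with states in $\mathbb{R}^2$.}\label{alg:main}
Move the jobs to vertices of the net graph (Section~\ref{sec:preli})\;
If the instance is forced, compute the reference weights (Section~\ref{sec:dom})\;
Draw a randomly shifted quadtree and build the codebook of each cell (Section~\ref{sec:code})\;
Compute a plan by dynamic programming over the codebooks (Section~\ref{sec:dp})\;
\Return the jobs and transitions in the order of an Euler tour of the plan\;
\end{algorithm}

Our results have limits. They are restricted to the plane, so they leave open the CVRP in higher dimensions. They also require a fixed capacity, so Theorem~\ref{thm:delivery} does not contain the PTAS for the CVRP. We were unable to prove the following statement, which would contain both.

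\begin{conjecture}
The $k$-delivery problem with one commodity in $\mathbb{R}^2$ has a PTAS when $k$ is part of the input.
\end{conjecture}

\subsection{Overview of Techniques}

The parameters below are fixed in Section~\ref{sec:preli}. In particular, $A=\Theta(1/\eps)$, $J=\Theta(\log(n/\eps))$, and the input lies in $[0,L)^2$ for $L=2^J$. Let $\opt$ be the optimal cost.

\begin{definition}[plan]
A \emph{node} is a pair of a point and a state. A \emph{move} is an arc between two nodes of the same state. A job $j$ with transition $(\sigma,\sigma')$ gives a \emph{job arc} from $(s_j,\sigma)$ to $(t_j,\sigma')$. The \emph{divergence} $\dv F$ of a multiset $F$ of arcs is its out-degree minus its in-degree at each node. Let $\beta$ be the negative of the divergence of the job arcs.

A \emph{plan} consists of a transition for each job and a multiset $f$ of moves with $\dv f=\beta$, such that all job arcs lie in one connected component of the graph formed by $f$ and the job arcs.
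\end{definition}

Let $\len{f}$ be the total length of $f$, and let $W$ be the total length of the job arcs. An Euler tour of the component containing the jobs gives a solution of cost at most $W+\len f$.

\begin{definition}[net graph]
The \emph{vertices} of the net graph are the dyadic squares $P\subseteq[0,L)^2$ of side $\ell(P)\in\{1,2,4,\dots,L\}$ that contain a start or end point of the input. Each vertex is located at its center. Two vertices are adjacent if one is a child of the other, or if they have the same side $\lambda$ and are at distance at most $2A\lambda$. A \emph{net move} is a move between adjacent vertices.
\end{definition}

Our first step shows that, on forced instances, some near-optimal plan is dominated by weights that the algorithm can compute. The proof is in Section~\ref{sec:dom}.

\begin{theorem}\label{thm:dom}
There is a plan $f$ consisting of net moves with $\E\len f\le \opt-W+O(\opt/A)$ and $f(e)\le\capa(e)$ for every net move $e$.
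\begin{itemize}
\item On general instances, $\capa(e):=n$.
\item On forced instances, $\capa(e):=3AJ\,w(e)$, where the random \emph{reference weights} $w(e)\ge1$ are computed in time $n(qAJ)^{O(1)}$ and satisfy
\[\sum_e w(e)\le n(qAJ)^{O(1)},\qquad \E\sum_e w(e)\len e=O(q^2A^6J^2\,\opt).\]
\end{itemize}
\end{theorem}

Next, we draw a randomly shifted quadtree, independently of $f$ and $w$. Each cell $Q$ is responsible for a set $V(Q)$ of vertices and has a grid of \emph{ports}.

\begin{definition}[boundary charge]
Let $f$ be the plan of Theorem~\ref{thm:dom}. The \emph{boundary charge} $z^*_Q$ is the restriction of $\beta$ to the nodes of $V(Q)$, minus the divergence of the moves of $f$ with both ends in $V(Q)$.

For an integer vector $z$ on nodes, let $\tr(z)$ be the minimum length of a multiset of moves with divergence $z$, or $\infty$ if there is none. A \emph{codebook} $\cZ(Q)$ is a set of integer vectors on the port nodes of $Q$. Its error is $\err(Q):=\min_{z\in\cZ(Q)}\tr(z-z^*_Q)$.
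\end{definition}

The second step separates connectivity from flow. A constant number of nodes per cell certifies connectivity, however large the flow is. The proof is in Section~\ref{sec:dp}.

\begin{theorem}\label{thm:dp}
Suppose that every $\err(Q)$ is finite and that the codebook of the root contains $0$. Then the dynamic program returns a plan of expected length at most
\[\E\len f+O(\opt/A)+2\,\E\sum_Q\err(Q).\]
\end{theorem}

The third step constructs small codebooks. The proof is in Section~\ref{sec:code}.

\begin{theorem}\label{thm:code}
There are codebooks satisfying the hypotheses of Theorem~\ref{thm:dp} with $\E\sum_Q\err(Q)=O(\opt/A)$. Each has size at most $\exp\big((qA)^{O(1)}J\big)$. On forced instances, each has size at most $\exp\big((qA)^{O(1)}\sqrt J\log^2J\big)$.
\end{theorem}

\begin{remark}
The saving from $J$ to $\sqrt J$ comes from entropy. The relative entropy of $f$ with respect to $w$ is only $O(\log(qAJ))$ per unit of length, and it is shared among $J$ scales. So at a typical scale, $f$ is locally proportional to $w$ up to a relative error of about $1/\sqrt J$. About $\sqrt J$ coefficients then describe the flow through a side as accurately as $J$ portals would.
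\end{remark}

\subsection{Related Work}

\paragraph{Euclidean CVRP.}
The closest earlier work that we build on is that of Sitters~\cite{Sit25}. He reduces the CVRP to finding connected integral flows, and rounds the flows at the portals of Arora's dynamic program to obtain running time $n^{O(\log\log n)}$ for fixed $\eps$. Our codebook for general instances is a simple quantization of portal flows to $O(\log n)$ bits. We claim no novelty for that step, which may overlap with~\cite{FGMRS26}.

\paragraph{Pickups and Deliveries.}
Anily and Hassin~\cite{AH92} studied unit-capacity problems with several commodities, and Baltz and Srivastav~\cite{BS05} studied the Euclidean bipartite TSP. For the dial-a-ride problem in general metrics, see Charikar and Raghavachari~\cite{CR98}, Gupta, Hajiaghayi, Nagarajan, and Ravi~\cite{GHNR10}, and Zhao and Xiao~\cite{ZX26a,ZX26b}.

\paragraph{Sources of Our Tools.}
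The shifted quadtree and the ports come from Arora~\cite{Aro98}. Restricting a tour to a spanner goes back to Rao and Smith~\cite{RS98}, and our net graph is a standard hierarchical spanner~\cite{GGN06}. The reference weights use the quadtree matching of~\cite{Cha02,IT03}. Lemma~\ref{lem:sun} is a form of the classical rising sun argument. The charging in Lemma~\ref{lem:links} adapts the sparsity-sensitive patching of Kisfaludi-Bak, Nederlof, and W\k{e}grzycki~\cite{KNW21}. Spreading an entropy budget over many steps is familiar from correlation rounding~\cite{RT12}.

\subsection{Notations and Preliminaries}\label{sec:preli}

The notation $O(\cdot)$ hides only absolute constants. For a function $f$ on arcs and a set $B$ of arcs, we write $f(B):=\sum_{e\in B}f(e)$.

\paragraph{Parameters.}
Let $A\ge4$ be a power of two with $A=\Theta(1/\eps)$. Let $L=2^J$ be the least power of two that is at least $An$. Let $\rho:=cq^2A^4$, where $c\ge1$ is the absolute constant from Lemma~\ref{lem:gates}. Let $M$ and $N$ be the least powers of two with
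\[M\ge\rho^2AJ,\qquad N\ge A^2\sqrt J\log_2M.\]
Then $2A\le N\le M$. We scale the input into $[0,L)^2$ so that the longer side of its bounding box is $L/2$. Hence $\opt\ge L\ge An$. (If all points coincide, we skip the scaling; every solution is then optimal.)

\paragraph{Routes.}
For a net move $e$, let $P_e$ be its end of smaller side, or its tail in case of a tie. Let $\lambda(e):=\ell(P_e)$. Then $\lambda(e)/2\le\len e\le2A\lambda(e)$, and each vertex is $P_e$ for $O(qA^2)$ net moves. There are $O(nJ)$ vertices, and they have distinct centers. A closed curve of length $\opt\ge L$ meets $O(\opt/\ell)$ dyadic squares of side $\ell\le L$, so
\begin{equation}\label{eq:sides}
\sum_P\ell(P)=O(J\,\opt).
\end{equation}

For vertices $u,v$, let $\lambda(u,v)$ be the least power of two that is at least $\max\{d(u,v)/A,\ell(u),\ell(v)\}$. The ancestors of $u$ and $v$ of side $\lambda(u,v)$ are equal or adjacent. The \emph{route} from $u$ to $v$ climbs to the first of these ancestors, crosses to the second, and descends to $v$. Its length is $d(u,v)+O(\lambda(u,v))$, and the values $\lambda(e)$ on it sum to $O(\lambda(u,v))$. Moreover,
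\begin{equation}\label{eq:route}
\lambda(u,v)\le 2d(u,v)/A+\ell(u)+\ell(v).
\end{equation}

\paragraph{Moving the Jobs.}
For each job $j$, let $u,v$ be the unit squares containing $s_j,t_j$. We move $s_j$ and $t_j$ to the ancestors of $u$ and $v$ of side $\lambda(u,v)$. By~\eqref{eq:route},
\begin{equation}\label{eq:jobs}
\sum_j\big(\ell(s_j)+\ell(t_j)\big)=O(\opt/A+n)=O(\opt/A).
\end{equation}
So the cost of every solution changes by $O(\opt/A)$. From now on, $W$, $\beta$, and plans refer to the moved jobs. A job is a \emph{stop} if its two ends are now the same vertex. Otherwise it is a \emph{ride}. A ride joins adjacent vertices and has a single transition.

\paragraph{Cells.}
Let $(x_0,y_0)$ be uniform in $[0,L)^2$. The root cell is the square of side $2L$ centered at $(x_0,y_0)$, and we subdivide it into quarters down to side $1$. We ignore the null event that a vertex lies on a cell boundary, or that a net move passes through a port.

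The \emph{home} of a vertex $P$ is the cell of side $\ell(P)$ containing its center. A cell is the home of at most one vertex, its \emph{own vertex}. Let $V(Q)$ be the set of vertices whose home is $Q$ or a descendant of $Q$. We keep only the cells with $V(Q)\ne\emptyset$. Every such cell other than the root meets a dyadic square of the same side that is a vertex. So there are $O(nJ)$ cells, and $\sum_Q\ell(Q)=O(J\,\opt)$ by~\eqref{eq:sides}.

The \emph{ports} of $Q$ are the $(M+1)^2$ points of its grid of spacing $\ell(Q)/M$. They include the center of $Q$. Ports of different cells count as different points, even when they coincide. The \emph{meeting cell} of an edge is the lowest common ancestor of the homes of its ends.

\section{Proof of Theorem~\ref{thm:dom}}\label{sec:dom}

Take an optimal solution, move its jobs, and replace each move between consecutive jobs by its route. By~\eqref{eq:route} and~\eqref{eq:jobs}, we obtain a plan $f_0$ with $f_0(e)\le n$ and
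\begin{equation}\label{eq:f0}
\len{f_0}\le\opt-W+O(\opt/A),\qquad\sum_ef_0(e)\lambda(e)=O(\opt/A).
\end{equation}
This proves the theorem for general instances. For the rest of this section the instance is forced, so the algorithm knows $\beta$.

\paragraph{Reference Weights.}
We first compute a multiset $R$ of at most $n$ moves with $\dv R=\beta$. We draw a separate randomly shifted quadtree, with leaves of side $1/4$. In each state, we match the positive and negative units of $\beta$ from the bottom up, as early as possible. The number of units that leave a cell unmatched is at most the number of moves of $f_0$ crossing its boundary. A move $e$ is cut at side $\ell$ with probability $O(\len e/\ell)$. Hence $\E\len R=O(J\,\opt)$.

Let $\cR$ consist of $R$ and one copy of every net move. For $a\in\cR$ with ends at vertices $u,v$, let $\spn(a):=\len a+\ell(u)+\ell(v)$. Define
\[w(P):=\sum_a\min\Big\{1,\frac{\spn(a)}{\ell(P)}\Big\},\qquad w(e):=w(P_e),\]
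where the sum is over the $a\in\cR$ that have an end within distance $2\ell(P)$ of the center of $P$. The term $a=e$ shows that $w(e)\ge1$.

Each $a$ contributes to $O(J)$ vertices. This gives the running time and the bound on $\sum_ew(e)$. It also gives $\sum_Pw(P)\ell(P)=O(J)\sum_a\spn(a)$. By~\eqref{eq:sides} and~\eqref{eq:jobs}, $\E\sum_a\spn(a)=O(qA^3J\,\opt)$. Since $\sum_ew(e)\len e=O(qA^3)\sum_Pw(P)\ell(P)$, the last bound of the theorem follows.

\medskip
The next lemma modifies any flow so that it is locally bounded by any other flow with the same divergence.

\begin{lemma}\label{lem:sun}
Let $F$ and $H$ be finite multisets of moves of positive length with $\dv F=\dv H$, and let $K\ge1$. There is a multiset $F'$ of moves with the same divergence and the following properties.
\begin{enumerate}
\item $\len{F'}\le\len F+4(\len F+\len H)/K$.
\item Every node is an end of at most as many moves of $F'$ as of $H$.
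\item For every point $p$ and every $\ell>0$, the number of moves of $F'$ that have length at least $\ell$ and an end within distance $\ell$ of $p$ is at most $(2K+1)\sum_a\min\{1,\len a/\ell\}$. The sum is over the $a\in H$ with an end within distance $2\ell$ of $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Reverse the moves of $H$ and call them \emph{marked}. Together with $F$, they decompose into closed trails. A subpath of a trail is \emph{thin} if its marked moves make up less than a $1/K$ fraction of its length. Let $U$ be the set of moves lying in some thin subpath. Every unmarked move is in $U$. A minimal family of thin subpaths covering $U$ covers each move at most twice. So the marked moves in $U$ have total length at most $2(\len F+\len H)/K$.

Let $F'$ consist of the following moves.
\begin{itemize}
\item The marked moves in $U$, in their original direction.
\item One \emph{chord} for each maximal run of consecutive moves in $U$, from the first node of the run to its last node. Closed runs give no chord.
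\end{itemize}
The chords and the marked moves outside $U$ form closed trails, so $\dv F'=\dv H$. Property~1 follows from the triangle inequality. Property~2 holds because each end of a chord is followed, on its trail, by an end of a marked move outside $U$.

For Property~3, consider a chord of length at least $\ell$ with an end $x$ within distance $\ell$ of $p$. The part of the trail outside its run has length at least $\ell$. Walk from $x$ away from the run, and take the shortest subpath of length at least $\ell$. Its first move is not in $U$, so this subpath is not thin. Its marked moves $a$ therefore satisfy $\sum_a\min\{1,\len a/\ell\}\ge1/K$, and each has an end within distance $2\ell$ of $p$.

A marked move lies in at most one of these subpaths for each walking direction. Indeed, if it lay in two, then one of the two runs would fit within distance less than $\ell$ along the trail from the end of the other. This accounts for the factor $2K$. Each move of $H$ that is copied into $F'$ and has length at least $\ell$ contributes $1$ to the sum by itself.
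\end{proof}

Let $S$ contain one copy of each move used by $f_0$. Apply Lemma~\ref{lem:sun} with $K=AJ$, with $F=f_0-S$, and with $H$ equal to $R$ together with the reverse of $S$. Let $f$ consist of $S$ and the routes of the moves of $F'$. Then $\dv f=\beta$, and $S$ keeps the job arcs connected. So $f$ is a plan.

By Property~1, $\len S+\E\len{F'}\le\len{f_0}+O(\opt/A)$. By Property~2, \eqref{eq:jobs}, and~\eqref{eq:f0}, the sides of the ends of the moves of $F'$ sum to $O(\opt/A)$. By~\eqref{eq:route}, routing $F'$ therefore adds $O(\opt/A)$ in expectation.

It remains to bound $f(e)$. Let $P=P_e$ and $\ell=\ell(P)$, and note that $H\subseteq\cR$. If the route from $u$ to $v$ uses $e$, then $\lambda(u,v)\ge\ell$, and $u$ or $v$ is $P$ or a descendant of $P$. There are two cases.
\begin{itemize}
\item If $d(u,v)\ge\ell$, then Property~3 bounds the number of such moves by $(2K+1)w(P)$.
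\item If $d(u,v)<\ell$, then $u$ or $v$ has side at least $\ell$, and both are within distance $2\ell$ of the center of $P$. A move of $H$ with an end at such a vertex contributes $1$ to $w(P)$. By Property~2, there are at most $2w(P)$ such moves in $F'$.
\end{itemize}
Thus $f(e)\le1+(2K+3)w(e)\le3AJ\,w(e)$. The theorem follows.

\section{Proof of Theorem~\ref{thm:dp}}\label{sec:dp}

\subsection{The Dynamic Program}

A \emph{configuration} of a cell $Q$ is a pair $(z,\Pi)$. Here $z\in\cZ(Q)$, and $\Pi$ is a family of disjoint nonempty sets of port nodes of $Q$, called \emph{classes}, with at most $\rho$ nodes in total.

A \emph{partial plan} for $(z,\Pi)$ chooses transitions for the stops in $V(Q)$ and a multiset of moves of divergence $\beta|_{V(Q)}-z$. In the graph formed by these moves and the job arcs with both ends in $V(Q)$, we require that
\begin{itemize}
\item each class lies in one component, and
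\item each node of $V(Q)$ incident to a job arc is connected to some class.
\end{itemize}

We process the cells from the bottom up. At a cell $Q$, we enumerate a configuration $(z,\Pi)$, a configuration $(z_{Q'},\Pi_{Q'})$ for each child $Q'$, and the number of stops at the own vertex that use each transition. Whether these numbers can be realized is a bipartite matching problem. They determine the restriction $\beta_Q$ of $\beta$ to the own vertex.

The \emph{local nodes} are the nodes in the classes of $Q$ and of its children, the nodes of the own vertex, and the nodes at the center of $Q$. There are $O(\rho)$ of them. We also enumerate a set $\Gamma$ of \emph{connections}. For each ordered pair $(y,y')$ of local nodes, it may contain one connection of each of two kinds.
\begin{enumerate}
\item[(i)] The move from $y$ to $y'$, if their states agree.
\item[(ii)] A connection through a ride whose meeting cell is $Q$. If its job arc goes from $a$ to $a'$, we add both moves between $y$ and $a$, and both moves between $a'$ and $y'$. We use the cheapest ride with the right states.
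\end{enumerate}

Form a graph on the local nodes from $\Gamma$ and the stops at the own vertex, and contract each class of each child. The choice is \emph{valid} if, in this graph, each class of $\Pi$ lies in one component, and some class of $\Pi$ is connected to each class of each child and to each node of the own vertex that is incident to a job arc. The \emph{local cost} is
\begin{equation}\label{eq:local}
\len\Gamma+\tr\Big(\sum_{Q'}z_{Q'}+\beta_Q-z-\dv\Gamma\Big),
\end{equation}
where $\len\Gamma$ and $\dv\Gamma$ refer to the added moves. The value of $(z,\Pi)$ is the minimum, over valid choices, of the local cost plus the values of the children.

By induction, every finite value is the length of a partial plan. To obtain it, combine the partial plans of the children, the moves of $\Gamma$, and a multiset attaining the term $\tr$ in~\eqref{eq:local}. At the root, we return the best configuration with $z=0$ and a single class. Its partial plan is a plan.

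\subsection{A Certificate of Connectivity}

Take the component of the plan $f$ that contains the job arcs, and keep one arc from each set of arcs with the same tail and head. Order its moves and rides in a way that does not depend on the quadtree.

Two of these arcs are \emph{twins at side $\lambda$} if their tails have the same state and belong to $V(Q)$ for one cell $Q$ of side $\lambda$, and likewise for their heads. Let $\lambda^*(e)$ be the least side at which $e$ has an earlier twin, or $\infty$ if there is none. We \emph{discard} $e$ if its ends lie in different cells of side $A\lambda^*(e)$.

When we discard $e$, we join each end of $e$ and of its earlier twin to the center of its cell of side $\lambda^*(e)$. The joining path stays in one state. It goes to the center of the home of the end, and then through the centers of the successive ancestors. We call its edges \emph{links}. These four paths have total length $O(\lambda^*(e))$.

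Let $\cK$ be the undirected graph of the remaining arcs, the stops, and the links. By induction on the order, the ends of each discarded arc are connected in $\cK$. So $\cK$ is connected and contains every node incident to a job arc.

\begin{lemma}\label{lem:links}
The links have expected total length $O(\opt/A)$.
\end{lemma}

\begin{proof}
Fix $f$, an arc $e$, and $y_0$. For real $X$, let $\lambda_X$ be the value that $\lambda^*(e)$ takes when $x_0\equiv X\pmod L$. Suppose that $e$ is discarded because a vertical line $x=X$ of the grid of side $A\lambda^*(e)$ separates its ends. The grids of sides up to $A\lambda^*(e)$ are then the same as for $x_0\equiv X$. Hence $\lambda_X=\lambda^*(e)$.

Let $\Xi_\lambda$ be the set of $X$ between the abscissas of the ends of $e$ with $\lambda_X=\lambda$. The expected number of lines of the grid of side $A\lambda$ in $\Xi_\lambda$ is the measure of $\Xi_\lambda$ divided by $A\lambda$. The sets $\Xi_\lambda$ are disjoint. So vertical lines contribute at most $\len e/A$ to the expectation of $\lambda^*(e)\cdot\mathbf 1[e\text{ is discarded}]$. Horizontal lines are symmetric. Finally, $\E\sum_e\len e\le\E\len f+W=O(\opt)$.
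\end{proof}

The home of a node of $\cK$ is the home of its vertex, or, for the center of a cell, that cell. Let $\cK_Q$ be the subgraph induced by the nodes whose home is $Q$ or a descendant of $Q$. Fix a node $o$ incident to a job arc. The \emph{gates} of $Q$ are the nodes of $\cK_Q$ with a neighbor outside $\cK_Q$, together with $o$ if it lies in $\cK_Q$. Since $\cK$ is connected, every component of $\cK_Q$ contains a gate.

\begin{lemma}\label{lem:gates}
Every cell has at most $\rho=cq^2A^4$ gates, for an absolute constant $c$.
\end{lemma}

\begin{proof}
Let $\ell=\ell(Q)$. Links leave $\cK_Q$ only at the center of $Q$, which gives at most $q$ gates. There are $O(A^2)$ vertices of side at least $\ell/A$ in $V(Q)$, which give $O(qA^2)$ gates.

Every other gate except $o$ is the end of an undiscarded arc that leaves $\cK_Q$ and whose smaller end has side at most $\ell/(2A)$. Such an arc has length at most $\ell$. Its ends have side at most $\ell/A$ and lie in different cells of side $\ell$. No two such arcs are twins at side $\ell/A$, since the later one would have been discarded. Their ends lie in $9A^2$ cells of side $\ell/A$. So there are at most $(9qA^2)^2$ of them.
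\end{proof}

\subsection{The Value of the Dynamic Program}

We exhibit a valid choice at every cell $Q$. Let $z_Q$ attain $\err(Q)$. Replace each gate of $Q$ by the nearest port node of the same state. Let $\Pi_Q$ be the finest partition of these port nodes in which the gates of each component of $\cK_Q$ fall in one class. At the root, $z^*_Q=0$ and $o$ is the only gate, so we take $z_Q=0$ and have a single class. For the stops, we use the transitions of $f$.

Consider an edge of $\cK$, other than a stop, with meeting cell $Q$. Each of its ends is a gate of a child, a node of the own vertex, or a node at the center. In the first case, replace the end by its port node in that child. We then put into $\Gamma$
\begin{itemize}
\item for a move, the corresponding connection of kind~(i);
\item for a link, the two opposite connections of kind~(i);
\item for a ride, the corresponding connection of kind~(ii).
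\end{itemize}
Each gate of $Q$ is also a gate of a child, a node of the own vertex, or a node at the center. We join the corresponding local node to the port node of the gate in $Q$ by two opposite moves. If a connection occurs twice, we keep one copy; by the triangle inequality, this does not increase~\eqref{eq:local}.

The choice is valid. Indeed, a path in $\cK_Q$ enters and leaves each $\cK_{Q'}$ at gates of the child $Q'$, and every component of $\cK_Q$ contains a gate of $Q$.

Let $f_Q$ be the part of $f$ with meeting cell $Q$. By the definition of the boundary charges,
\[\sum_{Q'}z^*_{Q'}+\beta_Q-z^*_Q=\dv f_Q.\]
The moves of $\cK$ with meeting cell $Q$ are part of $f_Q$. The rest of $f_Q$ can be paid for by the term $\tr$. There are $O(\rho^2)$ connections, and each end was displaced by $O(\ell(Q)/M)$. Hence the local cost is at most
\[\len{f_Q}+2\cdot(\text{length of the links with meeting cell }Q)+O\Big(\frac{\rho^2\ell(Q)}M\Big)+\err(Q)+\sum_{Q'}\err(Q').\]
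We sum over all cells. The third terms add up to $O(\rho^2J\,\opt/M)=O(\opt/A)$. The theorem follows from Lemma~\ref{lem:links}.

\section{Proof of Theorem~\ref{thm:code}}\label{sec:code}

\subsection{The Codebooks}

Fix a cell $Q$ of side $\ell$. A net move $e$ is \emph{short} if $\lambda(e)\le\ell/N$. An end of a short move belongs to $V(Q)$ exactly when it is located in $Q$. On general instances, the \emph{segments} of $Q$ are its four sides. On forced instances, we cut each side into $N$ equal segments. We form two kinds of \emph{groups}.
\begin{itemize}
\item Each net move that is not short and has exactly one end in $V(Q)$ is a group by itself.
\item For each segment, state, and direction (outward or inward), the short moves of that state that cross the segment in that direction form a \emph{segment group}. Empty groups are ignored.
\end{itemize}

Consider a move $e$ of the first kind with $\lambda(e)=\lambda$. The vertex $P_e$ is the own vertex, or it lies within distance $2A\lambda$ of the boundary of $Q$. This leaves $O(A\ell/\lambda+A^2)$ choices for $P_e$. Summing over $\ell/N<\lambda\le\ell$ shows that there are $O(qA^4N)$ groups in total.

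Let $B$ be a segment group, and let $p_0,\dots,p_m$ be the ports along its segment $I_B$. Let $B_i$ be the set of moves in $B$ that cross before $p_i$. A \emph{profile} is a sequence $0=\varphi_0\le\dots\le\varphi_m=1$. On general instances, we allow every profile whose values are multiples of $1/M$. On forced instances, we allow only the profile $\varphi_i=w(B_i)/w(B)$.

A vector of $\cZ(Q)$ is built as follows.
\begin{enumerate}
\item For each group $B$, choose an integer $0\le t_B\le\capa(B)$ with at most $1+\log_2M$ significant binary digits. The charges of $B$ are placed in its state. They are positive if $B$ is outward and negative if it is inward.
\item For a group of the first kind, place $t_B$ units at the port nearest to its end in $V(Q)$.
\item For a segment group, choose an allowed profile. Place $[t_B\varphi_{i+1}]-[t_B\varphi_i]$ units at $p_i$ for each $i<m$, where $[\cdot]$ rounds to a nearest integer.
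\item In each state, add a charge at the lower left corner of $Q$ to set the total. On general instances, the total may be any integer in $[-n,n]$. On forced instances, it must be the sum of $\beta$ over $V(Q)$ in that state.
\end{enumerate}

There are $M^{O(1)}$ choices for each $t_B$. So on forced instances the codebook has size $\exp(O(qA^4N\log M))$. On general instances, there is a further factor of at most $4^{8qM}(2n+1)^q$. These are the claimed sizes. The root has no groups, and its codebook contains $0$.

For a segment group $B$, let $D(B)$ be the minimum over allowed profiles of $\max_i|f(B_i)-f(B)\varphi_i|$.

\begin{lemma}\label{lem:err}
We have
\[\err(Q)=O\Big(\sum_ef(e)\len e+\frac\ell M\sum_Bf(B)+\sum_{B}\len{I_B}\,D(B)\Big).\]
The first sum is over the short moves crossing the boundary of $Q$, the second over all groups, and the third over the segment groups.
\end{lemma}

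\begin{proof}
Since $\dv f=\beta$, the vector $z^*_Q$ has $+f(e)$ at the tail of each move leaving $V(Q)$, and $-f(e)$ at the head of each move entering $V(Q)$. For each short move, slide its charge to the point where it crosses the boundary. A short move that cuts across $Q$ with both ends outside gets two opposite charges at its two crossing points. These changes cost at most the first sum.

Next, move each crossing charge to the preceding port of its segment, and each other charge to the nearest port. This costs $O(\ell/M)$ per unit. Choose $t_B$ by rounding $f(B)$ down, so that $0\le f(B)-t_B\le f(B)/M$. Choose profiles attaining $D(B)$. Because $f(B_i)$ is an integer,
\[\big|f(B_i)-[t_B\varphi_i]\big|\le2\big|f(B_i)-t_B\varphi_i\big|\le2D(B)+2f(B)/M.\]
This bounds the flow needed between consecutive ports of $I_B$ to turn the true charges into the chosen ones. Finally, we move the $f(B)-t_B$ remaining units of each group to the corner, at cost $O(\ell f(B)/M)$. The totals in each state have not changed, so the result belongs to $\cZ(Q)$.
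\end{proof}

We now sum the three terms over all cells. A move $e$ crosses the grid of side $\ell$ an expected $O(\len e/\ell)$ times. The first terms therefore have expected sum
\[\sum_ef(e)\len e\sum_{\ell\ge N\lambda(e)}O\Big(\frac{\len e}\ell\Big)=O\Big(\frac{A\len f}N\Big)=O\Big(\frac{\len f}A\Big).\]

A move $e$ belongs to a group of a cell of side $\ell$ only if it crosses the boundary of that cell, or if it joins the own vertex to its parent. In the latter case $\ell\le2\len e$. So each level contributes $O(\len f/M)$ to the expected sum of the second terms, and all levels together contribute $O(J\len f/M)=O(\len f/A)$.

On general instances, $D(B)\le f(B)/M$, so the third term is at most the second. Since $\E\len f=O(\opt)$, the next lemma completes the proof.

\subsection{The Entropy Bound}

\begin{lemma}\label{lem:entropy}
On forced instances, $\E\sum_Q\sum_B\len{I_B}\,D(B)=O(\opt/A)$.
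\end{lemma}

\begin{proof}
By symmetry, we consider only moves crossing vertical segments from left to right. Condition on $f$, $w$, and $y_0$. This fixes the dyadic subintervals $I$ of the vertical range of the root.

Fix a state and a real number $X$. Let $E$ be the set of net moves of this state that cross the line $x=X$ from left to right. Let $B(I)$ be the set of $e\in E$ that cross at a height in $I$ and have $\lambda(e)\le\len I$. These sets do not depend on $x_0$. Every segment group on this line is $B(I)$ for its segment $I$.

For a set $B$ of moves, define
\[\Phi(B):=f(B)\ln\frac{f(B)}{w(B)},\]
with $\Phi(B):=0$ if $f(B)=0$. The set $B(I)$ is partitioned into the sets of the two halves of $I$ and the singletons $\{e\}$ with $\lambda(e)=\len I$. Let $\delta(I)$ be the sum of $\Phi$ over these parts, minus $\Phi(B(I))$. By the log-sum inequality~\cite{CT06}, $\delta(I)\ge0$.

The sum of the $\delta(I)$ telescopes. We use $f(e)\le3AJ\,w(e)\le Mw(e)$ and the inequality $\ln u\le\ln M^2+u/M^2$. For $f(E)>0$, we obtain
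\begin{equation}\label{eq:budget}
\sum_I\delta(I)=\sum_{e\in E}\Phi(\{e\})-\Phi(E)\le f(E)\ln M+f(E)\ln\frac{w(E)}{f(E)}\le3f(E)\ln M+\frac{w(E)}{M^2}.
\end{equation}
The final bound is trivial if $f(E)=0$.

Now repeat the partition of $B(I)$ until the intervals have length $\len I\,N/M$. When $I$ is a segment, this length is the spacing of its ports. Let $\mathcal C$ be the resulting partition, and let $\Delta(I)$ be the sum of the $\delta(I')$ over the intervals $I'$ that were split. Thus $\Delta(I)=\sum_{C\in\mathcal C}\Phi(C)-\Phi(B(I))$. Writing $B=B(I)$, define
\[\widehat D(I):=\sum_{C\in\mathcal C}\Big|f(C)-f(B)\frac{w(C)}{w(B)}\Big|.\]
When $B$ is a segment group, each $B_i$ is a union of parts of $\mathcal C$, so $D(B)\le\widehat D(I)$.

Pinsker's inequality~\cite{CT06} states that $(\sum_i|a_i-b_i|)^2\le2\sum_ia_i\ln(a_i/b_i)$ for probability vectors $a,b$. Applied to $f(C)/f(B)$ and $w(C)/w(B)$, it gives
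\begin{equation}\label{eq:pinsker}
\widehat D(I)^2\le2f(B(I))\,\Delta(I).
\end{equation}
Each move lies in at most $J+2$ of the sets $B(I)$, and each $\delta(I')$ occurs in at most $\log_2M$ of the sums $\Delta(I)$. Hence
\begin{equation}\label{eq:counts}
\sum_If(B(I))\le(J+2)f(E),\qquad\sum_I\Delta(I)\le\log_2M\sum_I\delta(I).
\end{equation}

The set $B(I)$ on the line $x=X$ is a group of at most two cells. These have side $N\len I$, and they exist only if $X\equiv x_0\pmod{N\len I}$. Averaging over $x_0$ therefore cancels the factor $\len{I}$, and the expectation that we want is at most
\[\frac2N\,\E\sum_{\text{states}}\int\sum_I\widehat D(I)\,dX.\]
Summed over the states, $\int f(E)\,dX\le\len f$ and $\int w(E)\,dX\le\sum_ew(e)\len e$. By Theorem~\ref{thm:dom}, these have expectations $O(\opt)$ and $O(M^2\opt)$. We apply the Cauchy--Schwarz inequality to~\eqref{eq:pinsker}, and then use~\eqref{eq:budget} and~\eqref{eq:counts}. The last display is at most
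\[\frac{O(1)}N\,\big(J\,\opt\big)^{1/2}\big(\opt\,\log^2M\big)^{1/2}=O\Big(\frac{\sqrt J\log M}N\,\opt\Big)=O\Big(\frac\opt A\Big).\qedhere\]
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

By Theorems~\ref{thm:dom}, \ref{thm:dp}, and~\ref{thm:code}, the dynamic program returns a plan of expected length at most $\opt-W+O(\opt/A)$. Its Euler tour gives a solution for the moved jobs. By~\eqref{eq:jobs}, this solution has expected cost $(1+O(1/A))\,\opt$ for the original jobs. Taking $A$ to be a large enough multiple of $1/\eps$ gives the ratio.

We turn to the running time. There are $O(qA^2nJ)$ net moves, and each belongs to $O(AJ)$ groups. So we can list the groups and the profiles given by $w$ in time $n(qAJ)^{O(1)}$. The same time suffices to find, for every cell and every pair of possible local nodes, the cheapest ride with that meeting cell.

At each of the $O(nJ)$ cells, we enumerate
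\begin{itemize}
\item at most five vectors from codebooks;
\item $M^{O(\rho)}$ families of classes and $2^{O(\rho^2)}$ sets of connections;
\item on general instances, at most $(n+1)^{q^2}$ choices for the stops.
\end{itemize}
Each evaluation of $\tr$ is a transportation problem on $O(qM^2)$ nodes, and takes time $M^{O(1)}$. By Theorem~\ref{thm:code} and $J=O(\log(n/\eps))$, filling the tables takes the claimed time in both cases.

Finally, we list the moves of the plan to find an Euler tour. The transport at a cell can be carried out by direct moves, whose number is at most the total absolute charge involved. Over all cells, the number of moves is therefore at most $(qAJ)^{O(1)}\big(n+\sum_e\capa(e)\big)$. This is $(nqA)^{O(1)}$ in general, and $n(qAJ)^{O(1)}$ on forced instances by Theorem~\ref{thm:dom}. The theorem follows.

\section{Proofs of Theorems~\ref{thm:unit}, \ref{thm:delivery}, and~\ref{thm:darp}}

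\begin{proof}[Proof of Theorems~\ref{thm:unit} and~\ref{thm:delivery}]
The stacker crane problem is a forced instance with one state. It has one job for each item, and one job that starts and ends at the depot.

For the $k$-delivery problem, the states are the vectors of $g$ nonnegative integers with sum at most $k$. So $q\le(g+1)^k$. Each terminal is a job whose transitions add or remove one item of its commodity. The depot is a job whose only transition goes from the empty load to itself. For $k=1$, the instance is forced. (For the bipartite TSP without a depot, we omit the depot job.) Both theorems now follow from Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:darp}]
Let item $i$ go from $s_i$ to $t_i$. Let $\opt$ be the optimal cost, and let $\Lambda>0$ be the diameter of the input. Then $\opt\ge2\Lambda$ and $k\,\opt\ge\sum_id(s_i,t_i)$. Let $r_i$ be the least power of two that is at least $\max\{d(s_i,t_i),\eps\Lambda/n\}$. The $r_i$ take $O(\log(n/\eps))$ values, and $\sum_ir_i\le3k\,\opt$.

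Let $b:=\lceil k/\eps\rceil$. The \emph{type} of item $i$ consists of $r_i$ and the two squares containing $s_i$ and $t_i$ in the grid of spacing $r_i/b$. Its \emph{commodity} consists of $r_i$, the integer coordinates of the first square modulo $10b^2$, and the offset between the two squares. There are $g=O(b^6\log(n/\eps))$ commodities. If items $i$ and $i'$ have the same commodity but different types, then $d(s_i,t_{i'})\ge b\,r_i$.

Making the items of each commodity interchangeable gives a $k$-delivery instance of optimal cost at most $\opt$. By Theorem~\ref{thm:main}, we find a tour for it of length $C$ with $\E\,C\le(1+\eps)\opt$. At each delivery, we choose arbitrarily which item of the right commodity is unloaded. Suppose that item $i$ is unloaded at $t_{i'}$. We repair the tour as follows.
\begin{itemize}
\item If $i$ and $i'$ have the same type, we make a detour from $t_{i'}$ to $t_i$ and back, and unload the item at $t_i$. This costs at most $3r_i/b$.
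\item Otherwise, immediately after picking up item $i$, we carry it to $t_i$ and return to $s_i$. This costs at most $2r_i$, which is at most $2/b$ times the distance that the item traveled in the original tour.
\end{itemize}
The load never exceeds $k$, and every item now reaches its own destination. The items traveled a total distance of at most $kC$. So the repairs cost at most $9k\,\opt/b+2kC/b\le9\eps\,\opt+2\eps C$. Rescaling $\eps$ gives the ratio.

The running time is $n^{(q/\eps)^{O(1)}}$ with $q\le(g+1)^k$, which is the claimed bound. If the origin--destination distances have a bounded ratio, then the $r_i$ take a bounded number of values. In that case $q$ does not depend on $n$, and the running time is polynomial.
\end{proof}

\end{document}
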